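\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\KK}{\mathcal K}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\II}{\mathcal I}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathsf P}
\newcommand{\eps}{\varepsilon}
\newcommand{\zin}{\zeta^{\rm in}}
\newcommand{\jb}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}

\begin{document}

\title[The well-posedness threshold for mass-subcritical NLS]
{The threshold of well-posedness for\\ mass-subcritical nonlinear Schr\"odinger equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
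Below $L^2$ the flow of a nonlinear Schr\"odinger equation is known not to be uniformly
continuous. We ask how far it remains continuous. Every mass-subcritical equation with power
nonlinearity, in any dimension and with either sign, is shown to be globally well-posed in
the space with Fourier weight $(\log|\xi|)^{-\gamma}$ for $\gamma\le|s_c|/2$, where $s_c<0$
is the scaling exponent. No integrability is used. For focusing equations in dimensions two
and three with power $p\ge2$ this range is exact: for every larger $\gamma$, a dense set of
data each have two different solutions, both limits of $H^2$ solutions. These are built from
an infinite chain of unstable standing waves, each of which amplifies a perturbation and
passes it to the next.
\end{abstract}

\maketitle

\section{Introduction}

We study, for data of infinite mass, the Cauchy problem
\begin{equation}\label{NLS}\tag{NLS}
\left\{\begin{aligned}
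iu_t+\Delta u&=\omega|u|^{p-1}u\\ u(0,x)&=u_0(x)
\end{aligned}\right.
\end{equation}
on $\R^d$. Here $\omega=+1$ (\emph{defocusing}) or $\omega=-1$ (\emph{focusing}), and the
power is \emph{mass-subcritical}, $1<p<1+\frac4d$. Equivalently, the scaling exponent
$$s_c:=\frac d2-\frac2{p-1}$$
is negative. By a theorem of Tsutsumi \cite{Ts}, \eqref{NLS} has a global, locally Lipschitz
flow on $L^2$. If $\HH$ is a Banach space containing $L^2$ densely, we call \eqref{NLS}
\emph{well-posed in $\HH$} when, for each $T>0$, this flow extends to a continuous map from
$\HH$ to $C^0([0,T];\HH)$.

Scaling leaves room below $L^2$, but the Galilean symmetry is an obstacle. Kenig, Ponce and
Vega \cite{KPV} used it to show that the focusing cubic flow on the line is not uniformly
continuous in $H^s$ for $s<0$. Christ, Colliander and Tao \cite{CCT} proved this for both
signs, all dimensions and all sufficiently smooth powers. They point out that this form of
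ill-posedness is mild, and that one may reasonably ask for continuity alone.

That question has been answered for the cubic equation on the line. After a priori bounds
were found in \cite{CCT2}, \cite{KT}, Harrop-Griffiths, Killip and Vi\c san \cite{HKV} proved
well-posedness in $H^s$ for all $s>s_c=-\frac12$. Norm inflation occurs for $s\le-\frac12$
\cite{CCT}, \cite{Kis}. The proof in \cite{HKV} depends on complete integrability, and its
authors regard well-posedness beyond the range of uniform continuity as an apparent feature
of integrable systems. Other work on data of infinite mass treats radial data \cite{KMMV},
Fourier--Lebesgue spaces \cite{Gru}, and small data for cubic flows on the line \cite{IMT}.

Our purpose is to show that every mass-subcritical equation is well-posed beyond the
Galilean obstacle, and to find exactly how far for a family of non-integrable equations. The
answer is logarithmic. For $\gamma>0$ let $\HH_\gamma$ be the space with norm
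$$\|u\|_{\HH_\gamma}:=\big\|(\log(e+|\xi|))^{-\gamma}\,\widehat u(\xi)\big\|_{L^2},$$
so that $L^2\subset\HH_\gamma\subset H^s$ for all $s<0$. A wave of $L^2$ norm $m$ can amplify
a perturbation by $\exp(Cm^{2/|s_c|})$ in unit time, and by no more. A wave at relative
frequency $N$ perturbs it by a negative power of $N$. The two effects balance when
$m\sim(\log N)^{|s_c|/2}$, which suggests the critical exponent
$$\gamma_c:=\frac{|s_c|}2=\frac1{p-1}-\frac d4 .$$

\subsection{Well-posedness results}

\begin{theorem}\label{thm:wp}
Let $d\ge1$, $1<p<1+\frac4d$, $\omega=\pm1$ and $0<\gamma\le\gamma_c$. Then \eqref{NLS} is
well-posed in $\HH_\gamma$.
\end{theorem}

There is no restriction on the size of the data or the length of time, and the endpoint is
included. The examples of \cite{KPV}, \cite{CCT} persist in $\HH_\gamma$, since a solution of
$L^2$ norm $m$ has unit size there after a boost to frequency $N$ with $(\log N)^\gamma=m$.
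So whenever those examples are available, the flow of Theorem~\ref{thm:wp} is not uniformly
continuous on bounded sets.

The proof is in Section~\ref{sec:wp}. Every solution leaves some spherical shell of
frequencies almost empty, and the part inside that shell evolves almost autonomously.

\subsection{Ill-posedness results}

\begin{theorem}\label{thm:ip}
Let $d\in\{2,3\}$, $2\le p<1+\frac4d$, $\omega=-1$ and $\gamma>\gamma_c$. For each $u_0$ in a
dense subset of $\HH_\gamma$ there are two sequences $u^0_n$, $u^1_n$ of $H^2$ solutions of
\eqref{NLS} such that
\begin{enumerate}
\item $u^0_n(0)\to u_0$ in $\HH_\gamma$, and $\|u^1_n(0)-u^0_n(0)\|_{L^2}\to0$;
\item $u^0_n$ and $u^1_n$ converge in $C^0([0,1];\HH_\gamma)$ and in
$L^p_{\rm loc}([0,1]\times\R^d)$ to distributional solutions $u^0$ and $u^1$;
\item $u^0$ and $u^1$ do not agree on $[0,T]$ for any $T>0$.
\end{enumerate}
\end{theorem}

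Thus there is no continuous extension of the flow on any open subset of $\HH_\gamma$, for any
time, even with values in distributions. The same follows in $H^s$ for every $s<0$. The two
theorems together determine the threshold.

\begin{corollary}
If $d\ge2$ and $2\le p<1+\frac4d$, the focusing equation \eqref{NLS} is well-posed in
$\HH_\gamma$ if and only if $\gamma\le\gamma_c$.
\end{corollary}

For the nonlinearity $-|u|u$ the threshold is $\gamma_c=\frac12$ on $\R^2$ and
$\gamma_c=\frac14$ on $\R^3$.

The datum $u_0$ contains copies of an unstable standing wave at frequencies $V_j$, where
$V_{j+1}$ is a fixed power of $V_j$. The $j$-th wave amplifies a perturbation of size about
$V_{j+1}^{-1}$ to nearly unit size. It then collides with the $(j-1)$-st wave and leaves on
it a perturbation of size about $V_j^{-1}$. The times needed for these stages are summable,
so a perturbation at arbitrarily high frequency reaches any fixed one.
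Section~\ref{sec:wave} constructs the standing wave, Section~\ref{sec:coll} analyzes one
collision, and Section~\ref{sec:chain} assembles the chain.

\subsection{Further remarks}

We do not know whether $\gamma_c$ is the threshold for defocusing equations, and
Theorem~\ref{thm:ip} leaves out $p<2$ and the non-cubic equations on the line. For the cubic
equation on the line $\gamma_c$ is not the threshold, by \cite{HKV}. The
energy-supercritical questions raised in \cite{CCT} are not addressed here.

An inverse cascade of errors in finite time was envisaged by Lorenz \cite{Lor}, and
Coiculescu and Palasek \cite{CP} used a lacunary cascade to prove non-uniqueness for the
Navier--Stokes equations. Several of our tools are also borrowed. Resonant rectangles were
used to move mass to low frequency in \cite{CDS}. Unstable modes of multi-solitons were
controlled by a topological argument in \cite{CMM}. Splitting a solution among moving centers
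is standard for charge transfer models \cite{RSS}, and Lemma~\ref{lem:sigma} is a modified
energy estimate in the spirit of \cite{PTV}. The instability criterion in
Lemma~\ref{lem:Q} is of the type found by Grillakis \cite{Gri}, and unstable subcritical
standing waves in the plane were found by Mizumachi \cite{Miz}.

Write $\alpha=p-1$, $F(u)=\omega|u|^\alpha u$ and $\|\cdot\|=\|\cdot\|_{L^2}$. The real
derivative of $F$ is $F'(u)w=F_u(u)w+F_{\bar u}(u)\bar w$. The rescaling
$u_\lambda(x)=\lambda^{2/\alpha}u(\lambda x)$ multiplies the $L^2$ norm by $\lambda^{|s_c|}$.
A \emph{solution with force $f$} solves $iu_t+\Delta u=F(u)+f$. The letters $C$, $c$ denote
large and small positive constants that may change.

Let $X$ be the intersection of $L^\infty_tL^2_x$ with the admissible Strichartz spaces of
spatial exponents $2+\frac4d$ and $p+1$, and, after Section~\ref{sec:wp}, also $2p$. We use the
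local theory in the following form \cite{Caz}. On an interval of length $cm^{-2/|s_c|}$, a
solution of $L^2$ norm at most $m$ has $X$ norm $O(m)$, and its dependence on the datum and
on a force in $L^1_tL^2_x$ is Lipschitz with constant $C$. On an interval of length $T$ the
Lipschitz constant is therefore at most
\begin{equation}\label{lip}
\exp\big(C+CTm^{2/|s_c|}\big).
\end{equation}

\section{Well-posedness: The case $\gamma\le\gamma_c$}\label{sec:wp}

Fix $T$; constants in this section may depend on it. Let $P_R$ be the orthogonal projection
to $|\xi|\le R$, and put $\DD f(t)=-i\int_0^te^{i(t-s)\Delta}f(s)\,ds$. Let $\|u\|_{V^r}$ be
the sum of $\|u\|_{L^\infty L^2}$ and the $r$-variation of $e^{-it\Delta}u(t)$ in $L^2$ on
$[0,T]$. Fourier projections are contractions on $V^r$. We need three facts.

First, for right-continuous functions the $V^r$ norm controls each Strichartz norm whose time
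exponent exceeds $r$ \cite{HHK}. Hence
\begin{equation}\label{V1}
\|u\|_{L^{p+1}_{t,x}}\lesssim\|u\|_X\lesssim\|u\|_{V^2}^{1-c}\|u\|_{L^\infty L^2}^c .
\end{equation}
Second, with $r_0=(p+1)/p<2$, the dual Strichartz estimate on subintervals gives
\begin{equation}\label{V2}
\|\DD f\|_{V^{r_0}}\lesssim\|f\|_{L^{r_0}_{t,x}},\qquad\text{and}\qquad
\|u\|_{V^2}\lesssim\|u\|_{V^{r_0}}^{r_0/2}\|u\|_{L^\infty L^2}^{1-r_0/2}.
\end{equation}
Third, let $u$ be continuous and $\eta>0$. Freezing $e^{-it\Delta}u(t)$ until it has moved by
$\eta$ produces a function $u^\eta$ which is a free wave on each of at most
$1+\eta^{-2}\|u\|_{V^2}^2$ intervals. It satisfies $\|u-u^\eta\|_{L^\infty L^2}\le\eta$ and
$\|u^\eta\|_{V^2}\le\|u\|_{V^2}$.

\begin{lemma}\label{lem:overlap}
There is $c>0$ such that the following holds for small $\eps$ and large $N$. If $v_1,v_2$ are
continuous in $L^2$, have $V^2$ norm at most $N^\eps$, and have Fourier supports at distance
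at least $N^{1/2}/2$, then $\|\min(|v_1|,|v_2|)\|_{L^{p+1}_{t,x}}\le N^{-c}$.
\end{lemma}

\begin{proof}
Fix $\frac{d+3}{d+1}<r<\frac{d+2}d$. The bilinear restriction theorem \cite{Tao}, which is
elementary for $d=1$, states that
$$\|e^{it\Delta}f\;e^{it\Delta}g\|_{L^r_{t,x}}\lesssim\rho^{\,d-(d+2)/r}\|f\|\|g\|$$
when $\widehat f,\widehat g$ are supported in cubes of side $\rho$ at distance comparable to
$\rho$. The exponent is negative. By a Whitney decomposition and Cauchy--Schwarz, the
same bound therefore holds for any supports at distance at least $\rho$.

Take $\eta=N^{-\kappa}$ with $\kappa$ small and fixed, and $\eps\ll\kappa$. Summing over the
intervals of $v_1^\eta,v_2^\eta$ gives $\|v_1^\eta v_2^\eta\|_{L^r}\le N^{-c}$. Thus
$\min(|v^\eta_1|,|v^\eta_2|)$ is $O(N^{-c})$ in $L^{2r}$. It is $O(N^\eps)$ in $L^2$ and in
$L^{2+4/d}$, so it is $O(N^{-c})$ in $L^{p+1}$ by interpolation. Finally \eqref{V1} bounds
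$v_i-v_i^\eta$.
\end{proof}

Say that $u\in C^0_tL^2_x$ has \emph{error} $\delta$ if
$u=e^{it\Delta}u(0)+\DD F(u)+e$ with $\|e\|_{V^2}\le\delta$. Suppose that $u,u'$ have error
$\delta\le1$ and $L^\infty L^2$ norm at most $m\ge2$. The argument for \eqref{lip} gives
\begin{equation}\label{stab}
\|u\|_{V^2}\le m^C,\qquad
\|u-u'\|_{L^\infty L^2}\le e^{Cm^{2/|s_c|}}\big(\|u(0)-u'(0)\|+\delta\big).
\end{equation}

\begin{lemma}\label{lem:cut}
There are $\eps,c_0>0$ such that the following holds for large $N$. If $u,u'$ have error
$N^{-c_0}$ and $V^2$ norm at most $N^\eps$, then for some $R\in[N,2N]$ both $P_Ru$ and
$P_Ru'$ have error $2N^{-c_0}$. Moreover $\|P_Ru(t)\|^2$ and $\|P_Ru'(t)\|^2$ vary by at most
$N^{-c_0/2}$.
\end{lemma}

\begin{proof}
Take $\eta=N^{-\kappa}$ as above. The region $N\le|\xi|\le2N$ contains
$\lfloor N^{1/2}\rfloor$ disjoint shells of width $N^{1/2}$. The free waves making up
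$u^\eta$ and $(u')^\eta$ have total mass $O(N^{2\kappa+4\eps})$. So in one shell all of them
have norm at most $\eta$. Let $R$ be its middle radius, and let $u_-$ and $u_+$ be the parts
of $u$ inside and outside it. By \eqref{V1}, both $u-u_--u_+$ and $P_Ru-u_-$ are $O(N^{-c})$
in $X$.

The new part of the error of $P_Ru$ is $e'=P_R\DD F(u)-\DD F(P_Ru)$. Since
$$|F(a+b)-F(a)-F(b)|\lesssim\max(|a|,|b|)^\alpha\min(|a|,|b|),$$
Lemma~\ref{lem:overlap} and \eqref{V2} give, in $L^\infty L^2$,
$$e'=P_R\DD F(u_+)-(1-P_R)\DD F(u_-)+O(N^{-c}).$$
By duality, the first two terms are bounded by integrals $\iint|u_\pm|^p|v|$. Here $v$ is a
free wave of unit norm whose Fourier support is at distance $N^{1/2}/2$ from that of $u_\pm$.
As $|a|^p|b|\le\max(|a|,|b|)^p\min(|a|,|b|)$, these are $O(N^{-c})$ by
Lemma~\ref{lem:overlap}. Also $\|e'\|_{V^{r_0}}\le N^{C\eps}$. Hence
$\|e'\|_{V^2}\le N^{-c_0}$ by \eqref{V2}, with $c_0$ independent of small $\eps$.

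If $e$ is the total error of $P_Ru$, then
$\frac d{dt}\|P_Ru-e\|^2=-2\Im\int F(P_Ru)\bar e$. The integral of this in time is at most
$N^{C\eps-c_0}$, which gives the last claim. The same applies to $u'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
It suffices to show that the flow is uniformly continuous on $K\cap L^2$ for each compact
$K\subset\HH_\gamma$. Put $N_j=2^{2^j}$ and $m_j=2+\sup_{u_0\in K}\|P_{2N_j}u_0\|$. Compactness
gives $m_j=o(2^{j\gamma})$. Since $\gamma\le\gamma_c$,
\begin{equation}\label{subpoly}
\exp(Cm_j^{2/|s_c|})=N_j^{o(1)}\qquad(j\to\infty).
\end{equation}
Choose $j_0$, depending on $K$, so large that $m_{j+1}^C\le N_j^\eps$ for $j\ge j_0$.

Let $u,u'$ be solutions with data in $K\cap L^2$. For $n$ large, depending on these
solutions, Lemma~\ref{lem:cut} applies with $N=N_n$ and gives a radius $R_n$. The functions
$P_{R_n}u$, $P_{R_n}u'$ have $L^\infty L^2$ norm at most $m_n$ and error
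$2N_n^{-c_0}\le N_{n-1}^{-c_0}$. By \eqref{stab} the lemma applies to them with $N=N_{n-1}$.
Continuing, we get radii $R_j\in[N_j,2N_j]$ for all $j_0\le j\le n$.

The mass between consecutive radii is almost conserved, and the weight of $\HH_\gamma$ varies
there by a bounded factor. The mass beyond $R_n$ is as small as we wish if $n$ is large. Hence
$$\|(1-P_{R_j})u(t)\|_{\HH_\gamma}^2\lesssim\|(1-P_{N_j})u(0)\|_{\HH_\gamma}^2+N_j^{-c_0/2},$$
and likewise for $u'$. On the other hand, \eqref{stab} and \eqref{subpoly} give
$$\|P_{R_j}(u-u')(t)\|\le N_j^{o(1)}\big(\|u(0)-u'(0)\|_{\HH_\gamma}+N_j^{-c_0}\big).$$
These bounds are uniform on $K$. Choose $j$ large, and then $\|u(0)-u'(0)\|_{\HH_\gamma}$
small.
\end{proof}

\section{Ill-posedness: An unstable standing wave}\label{sec:wave}

From now on $d\in\{2,3\}$, $\omega=-1$ and $1\le\alpha<\frac4d$. In particular $\alpha<2$ and
$F'$ is locally Lipschitz. On a time interval of length at most one, H\"older's inequality gives
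\begin{equation}\label{holder}
\big\|(1+|u|)^{\alpha-1}vw\big\|_{L^1L^2}\lesssim(1+\|u\|_X)^{\alpha-1}\|v\|_X\|w\|_X .
\end{equation}

Let $Q$ be a real radial decaying solution of $-\Delta Q+Q=|Q|^\alpha Q$. It decays
exponentially. Linearizing \eqref{NLS} at $e^{it}Q$, with $u=e^{it}(Q+w_1+iw_2)$, gives
$w_t=\LL w$, where
$$\LL(w_1,w_2)=(L_-w_2,-L_+w_1),\quad L_-=-\Delta+1-|Q|^\alpha,\quad
L_+=-\Delta+1-p|Q|^\alpha .$$

\begin{lemma}\label{lem:Q}
$Q$ can be chosen so that $\LL$ has a positive eigenvalue.
\end{lemma}

\begin{proof}
Let $L_{\pm,l}$ be the restrictions to spherical harmonics of degree $l$, and put
$\nu_l=l(l+d-2)$. Integrals over radii are taken against $r^{d-1}dr$.

We first find $Q$ for which $L_{+,3}$ has a negative direction. If $f$ is the restriction of
$Q$ to a nodal annulus $a<r<b\le\infty$, then
$$\jb{L_{+,3}f,f}=-\alpha\int(|f'|^2+f^2)+\nu_3\int f^2r^{-2}.$$
This is negative if $a\ge4$, or if $b/a$ is close enough to $1$. For each $k$ there is a
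solution with exactly $k$ zeros \cite{JK}. Let $R$ be its last zero. We may assume that $R<4$
for all $k$. Pohozaev's identity on $r<R$ reads
$$\tfrac12R^dQ'(R)^2=\big(\tfrac d{p+1}-\tfrac{d-2}2\big)\int_0^R|Q|^{p+1}-\int_0^RQ^2 .$$
By Sobolev's inequality, each of the $k$ nodal domains in this ball contributes at least
$cR^{d-2-4/\alpha}$ to $\int|Q|^{p+1}$. Hence $R^{2+4/\alpha}Q'(R)^2\to\infty$ as
$k\to\infty$. So $h=|Q'(R)|^{-\alpha/(\alpha+2)}$ is $o(R)$. Rescaled about $R$ by the length
$h$, the solution converges to a nonzero periodic solution of $U''+|U|^\alpha U=0$. Thus $Q$
has another zero within $O(h)$ of $R$, and we have a thin nodal annulus.

Fix such a $Q$, and let $l\ge3$ be least such that $L_{-,l}$ is strictly positive. Then
$L_{+,l}$ has a negative direction. We have just seen this if $l=3$. If $l>3$, there is
$f\ne0$ with $\jb{L_{-,l-1}f,f}\le0$. Since $\nu_l\le2\nu_{l-1}\le p\nu_{l-1}$, it follows that
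$\jb{L_{+,l}f,f}<p\jb{L_{-,l-1}f,f}\le0$.

The operator $L_{+,l}+\mu^2L_{-,l}^{-1}$ has essential spectrum in $[1,\infty)$. It has a
negative eigenvalue for $\mu=0$, and is bounded below by $2\mu-\alpha\|Q\|_\infty^\alpha$. So
for some $\mu>0$ it annihilates some $f\neq0$. Then $(f,\mu L_{-,l}^{-1}f)$ is an eigenvector
of $\LL$ with eigenvalue $\mu$.
\end{proof}

We fix this $Q$, and allow constants to depend on it. By local smoothing and Duhamel's
formula, $e^{t\LL}$ differs from a unitary group on $L^2$ by a compact operator. Hence, for each
$\eps>0$, the spectrum of $\LL$ in $\Re z>\eps$ consists of finitely many eigenvalues of finite
multiplicity, and the growth bound of the group on the complementary subspace is at most
$\eps$ \cite[V.3]{EN}. Let $E_\eps$ be the corresponding real spectral subspace. The
generalized eigenfunctions of $\LL$ and $\LL^*$ for these eigenvalues are continuous, lie in
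$H^2$, and decay exponentially, because $Q$ and the free resolvent kernel do.

Let $\mu>0$ be the largest real part of an eigenvalue. Let $E$ be the real spectral subspace of
the eigenvalues with real part $\mu$, and $\PP$ the spectral projection onto it. We write
$|\zeta|$ for the $L^2$ norm on these finite-dimensional spaces. For some $0<g<\mu/2$ and all
$t\ge0$, $\zeta\in E$,
\begin{equation}\label{gap}
\jb t^{-C}e^{\mu t}|\zeta|\lesssim|e^{t\LL}\zeta|\lesssim\jb t^Ce^{\mu t}|\zeta|,\qquad
\|e^{t\LL}(1-\PP)\|\lesssim e^{(\mu-2g)t}.
\end{equation}

A small force can be compensated by a small change of the datum.

\begin{lemma}\label{lem:tune}
Let $\eps>0$, let $T$ be large depending on $\eps$, and let $\eta\le e^{-6\eps T}$. There is a
continuous map $f\mapsto z(f)\in E_\eps$, defined for $\|f\|_{L^1([0,T];L^2)}\le\eta$, such that
the solution with datum $Q+z(f)$ and force $f$ satisfies
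$\|e^{-it}u-Q\|_{X([0,T])}\le e^{2\eps T}\eta$.
\end{lemma}

\begin{proof}
Solve $w_t=\LL w+h$ with the $E_\eps$ component vanishing at time $T$ and the complementary
component vanishing at time $0$. The growth bound and Strichartz estimates on unit intervals
give $\|w\|_X\le C_\eps e^{3\eps T/2}\|h\|_{L^1L^2}$. By \eqref{holder}, the nonlinear terms in
the equation for $w=e^{-it}u-Q$ have Lipschitz constant $O(Te^{2\eps T}\eta)$ on the ball of
radius $e^{2\eps T}\eta$. Apply the contraction principle, and set $z(f)=w(0)$.
\end{proof}

\section{Ill-posedness: Collision analysis}\label{sec:coll}

All solutions in this section are considered on $[0,1]$. Put
$\|u\|_\Sigma=\|u\|_{H^2}+\|\jb x^2u\|$. Since $d\le3$, Sobolev interpolation shows that
$\|u\|_\Sigma$ controls the $C^{1/2}$ norm, and that
\begin{equation}\label{tails}
\ell^2\|u\|_{L^2(|x|>\ell)}+\jb x^{1/2}|u(x)|+\int_\R|u(x-te)|\,dt\lesssim\|u\|_\Sigma
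\end{equation}
for all $\ell\ge1$, all $x$ and all unit vectors $e$. For the last term, note that the $L^2$
norm of $u$ on a segment at distance at least $\ell$ from the origin is
$O(\ell^{-1}\|u\|_\Sigma)$.

After it has done its work, a standing wave in our chain will evolve in an unknown way. The
next lemma keeps it localized with polynomial constants, which \eqref{lip} would not give. Let
$\chi$ be a smooth cutoff equal to $1$ for $|x|\le1$ and $0$ for $|x|\ge2$.

\begin{lemma}\label{lem:sigma}
If $u$ is a solution with force $f$, and $\|u(0)\|_\Sigma+\|f\|_{L^1\Sigma}\le M$ with
$M\ge2$, then $\|u\|_{L^\infty\Sigma}\le M^C$.
\end{lemma}

\begin{proof}
Regularity persists \cite{Caz}, so only the bound is at issue. The mass and energy identities
and the Gagliardo--Nirenberg inequality give $\|u\|_{H^1}\le M^C$, and hence
$\|F(u)\|\le M^C$. Put $y=iu_t-f=-\Delta u+F(u)$, $Y=\|y\|_{L^\infty L^2}$ and
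$b=F_{\bar u}(u)$. Then
$$iy_t+\Delta y=F_u(u)y-b\bar y+h,\qquad\|h\|_{L^1L^2}\le M^C.$$
Strichartz estimates on intervals of length $M^{-C}$ give $\|y\|_X\le M^C(1+Y)$.

Let $b_N=F_{\bar u}(\chi(D/N)u)$. Its norms in $L^\infty W^{1,\infty}$ and $W^{1,1}_tL^\infty_x$ are
at most $(MN)^C$. Since $H^1\subset L^{2p}$ with room to spare,
$\|(b-b_N)y\|_{L^1L^2}\le N^{-c}M^C\|y\|_X$. Now
\begin{align*}
\tfrac d{dt}\|y\|^2&=-2\Im\int b\,\bar y^2+2\Im\int h\bar y,\\
\tfrac d{dt}\Re\int b_N\nabla\bar u\cdot\nabla\bar u&=-2\Im\int b_N\,\bar y^2+e(t),
\end{align*}
where an integration by parts shows that $\int|e|\le(MN)^C(1+Y)$. Subtracting and integrating,
$$Y^2\le N^{-c}M^C(1+Y)^2+(MN)^C(1+Y).$$
Taking $N$ to be a large power of $M$ bounds $Y$, and so the $H^2$ norm. Finally
$\frac d{dt}\|\jb x^2u\|\lesssim\|\jb x\nabla u\|+\|f\|_\Sigma\lesssim\|u\|_\Sigma+\|f\|_\Sigma$,
and Gronwall's inequality applies.
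\end{proof}

We consider four waves whose frequencies form a square:
$$k_0=0,\qquad k_1=Ve_1,\qquad k_2=Ve_2,\qquad k_3=V(e_1+e_2).$$
Given $t_*$, define the Galilean transformations
$$G_iu(t,x)=e^{ik_i\cdot x-i|k_i|^2(t-t_*)}u\big(t,x-2k_i(t-t_*)\big).$$
The phase of $G_3$ is the sum of those of $G_1$ and $G_2$. For complex numbers
$h_0,\dots,h_3$, let $\NN(h_0,\dots,h_3)$ be the average over $(\theta_1,\theta_2)$ in the
torus of
$$F(h_0+Z)-F(h_0),\qquad Z=h_1e^{i\theta_1}+h_2e^{i\theta_2}+h_3e^{i(\theta_1+\theta_2)}.$$
For functions $h_0,\dots,h_3\in\Sigma$ put
$$\KK[h](x)=-i\int_\R\NN\big(h_0(x),h_1(x-te_1),h_2(x-te_2),h_3(x-te_1-te_2)\big)\,dt .$$
This commutes with constant phases, and $\KK[h_\lambda]=\lambda\,\KK[h]_\lambda$.

\begin{lemma}\label{lem:coll}
There are $b,c>0$ such that the following holds for large $V$. Put $\tau=V^{-3/4}$, and let
$\tau\le t_*\le1-\tau$. Let $h_0,\dots,h_3$ have $\Sigma$ norm at most $M=V^b$. Let $u$ be the
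solution with datum $\sum G_ih_i|_{t=0}$ and force $f$, where $\|f\|_{L^1L^2}\le V^{-2}$. Then
$$u=\sum_{i=0}^3G_i\psi_i+r,$$
where $\psi_i$ is a solution with datum $h_i$ and force $f_i$, and:
\begin{enumerate}
\item[(a)] $\|\psi_i\|_{L^\infty\Sigma}\le(2+\|h_i\|_\Sigma)^C$, and
$\|r\|_X+\|f_i\|_{L^1L^2}\le V^{-3/4}$;
\item[(b)] $f_i$ has $L^1L^2$ norm at most $V^{-1-c}$ on the set $|t-t_*|\ge\tau$;
\item[(c)] if $\tilde\psi$ is the unforced solution equal to $\psi_0$ at time $t_*-\tau$, then in $L^2$
$$\psi_0(t_*+\tau)=\tilde\psi(t_*+\tau)+\frac1{2V}\KK[\psi(t_*-\tau)]+O(V^{-1-c}).$$
\end{enumerate}
The forces $f_i\in L^1L^2$ depend continuously on the $h_i$ and $f$. Moreover, for any two
quadruples in the ball of radius $M'\ge2$ of $\Sigma$,
\begin{equation}\label{Kholder}
\|\KK[h]-\KK[h']\|\le(M')^C\max_i\|h_i-h_i'\|^c .
\end{equation}
\end{lemma}

\begin{proof}
Put $N=V^{1/4}$, $\Pi=\chi(x/10N)\chi(D/N)$ and $\Pi_i=G_i\Pi G_i^{-1}$. Define the $\psi_i$ by
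the system
$$G_if_i=\Pi_i\EE,\qquad\EE=F(u)+f-\sum G_iF(\psi_i).$$
Since $\Pi$ maps $L^2$ to $\Sigma$ with norm $O(N^2)$, this system is locally well-posed, with
continuous dependence. The remainder satisfies
$$(i\partial_t+\Delta)r=\big(1-\textstyle\sum\Pi_i\big)\EE,\qquad r(0)=0.$$
We argue by continuity in time, assuming $\|\EE\|_{L^1L^2}\le V^{-4/5}$. Then
$\|f_i\|_{L^1\Sigma}\le1$, so Lemma~\ref{lem:sigma} applies, and (a) holds.

Let $\II=F(\sum G_i\psi_i)-\sum G_iF(\psi_i)$. Pointwise, $|\II|$ is at most $M^C$ times the
second largest of the $|G_i\psi_i|$. By \eqref{tails},
\begin{equation}\label{I}
\|\II(t)\|\le M^C\jb{V(t-t_*)}^{-2}.
\end{equation}
Also $|\EE-\II|\lesssim|f|+\sum|G_i\psi_i|^\alpha|r|+|r|^p$.

We claim that $r$ is small near each wave. Let $B$ be the ball $|x|\le V^{1/8}$. The local
smoothing estimate \cite{CS} gives
$$\|e^{it\Delta}\phi\|_{L^2(\R\times B)}\lesssim V^{-1/16}\|\phi\|
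\quad\text{if $\widehat\phi$ is supported in }|\xi|\ge N.$$
If instead $\phi$ is supported in $|x|\ge10N$, then $e^{it\Delta}\chi(D/N)\phi$ is
$O(V^{-10}\|\phi\|)$ on $[0,1]\times B$, by non-stationary phase. In the frame of the $i$-th
wave, $(1-\Pi_i)\EE$ is a sum of terms of these two types. Each $\Pi_l\EE$ with $l\ne i$ is of the
first type up to a negligible error. By Minkowski's inequality,
$$\|G_i^{-1}r\|_{L^2([0,1]\times B)}\lesssim V^{-1/16}\|\EE\|_{L^1L^2}.$$
Outside $B$ we have $|\psi_i|\le M^CV^{-1/16}$. Hence
$$\|\EE-\II\|_{L^1L^2}\lesssim V^{-2}+M^CV^{-1/16}\|\EE\|_{L^1L^2}+\|\EE\|_{L^1L^2}^p .$$
With \eqref{I}, and for small $b$, this gives $\|\EE\|_{L^1L^2}\le M^CV^{-1}$ and
$\|\EE-\II\|_{L^1L^2}\le V^{-1-c}$. This closes the continuity argument, and (b) follows from
\eqref{I}.

For $|t-t_*|\le\tau$ we have $e^{i(t_*+\tau-t)\Delta}\Pi=\Pi+O(V^{-1/4})$, and each $\psi_i$
moves by at most $M^C\tau$ in $L^2$. So, up to $O(V^{-1-c})$, the difference
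$(\psi_0-\tilde\psi)(t_*+\tau)$ equals $-i\int_{|t-t_*|\le\tau}\Pi\II\,dt$, with the $\psi_i$ frozen
at time $t_*-\tau$. In the variable $t'=2V(t-t_*)$, the frozen $\II$ is a function of
$(x,t',\theta_1,\theta_2)$ evaluated at $\theta_i=Vx_i-Vt'/2$. Its average in $\theta$ is the
integrand $\NN$ in $\KK$.

By \eqref{tails}, cutting this function off to $|x|,|t'|\lesssim\ell$ changes it by at most
$M^C\ell^{-1}$ in $L^1_{t'}L^2_x$. Inside that box it is H\"older continuous with constant
$M^C$. Take $\ell=V^{c_1}$ with $c_1\ll c_2\ll1$. Approximate the function there by a
trigonometric polynomial in $\theta$ of degree $V^{c_2}$, with coefficients smooth on the scale
$V^{-c_2}$. The error is $O(V^{-c})$ in $L^1_{t'}L^2_x$. Each nonzero harmonic has spatial
frequency at least $V/2$, so $\Pi$ removes it, while $\Pi$ preserves the zeroth harmonic, both
up to $O(V^{-10})$. This proves (c).

The same cutoff bounds the left side of \eqref{Kholder} by
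$(M')^C(\ell^{-1}+\ell\max\|h_i-h_i'\|)$. Optimize in $\ell$.
\end{proof}

In the chain, wave $0$ contains one standing wave and wave $1$ is the next, smaller in size
by a factor $\varrho$. Waves $2$ and $3$ are auxiliary. They are chosen so that an unstable
mode of wave $1$ excites an unstable mode of wave $0$. For a triple $a=(x_*,a_2,a_3)$, with
$x_*\in\R^d$ and $a_2,a_3\in C_c^\infty$, put
$$\KK_a[R,S]=\KK[R,\,S_\varrho(\cdot-x_*),\,a_2,\,a_3].$$

\begin{lemma}\label{lem:transfer}
For each $\varrho\ge1$ there are a finite set of triples $a$, with $\|a_2\|,\|a_3\|\le1$, and
real-linear maps $\mathcal T_a:E\to E$, such that
\begin{equation}\label{onto}
\max_a|\mathcal T_a\zeta|\ge c_\varrho|\zeta|\qquad(\zeta\in E).
\end{equation}
If $R\in\Sigma$ and $2+\|R\|+\|S\|_\Sigma\le\Lambda$, then
$\|\KK_a[R,S]\|\le C_\varrho\Lambda^C$. If also $S=Q+\zeta+e$ with $\zeta\in E$ and
$|\zeta|\le1$, then
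\begin{multline}\label{linearK}
\big|\PP\big(\KK_a[R,S]-\KK_a[R,Q]\big)-\mathcal T_a\zeta\big|\\
\le C_\varrho\Lambda^C\big(\|e\|^{3/4}+|\zeta|^2+|\zeta|\,\|\jb x^{-1}(R-Q)\|\big).
\end{multline}
\end{lemma}

\begin{proof}
Let $H=|h_1|+|h_2|+|h_3|$. The average of $Z$ is zero. So is that of $F(Z)$ when $h_2h_3=0$.
Considering $H\le|h_0|/2$ and $H\ge|h_0|/2$ separately, and using $1\le\alpha\le2$, we get
$$|\NN|\lesssim|h_0|H^\alpha+H^p\,1_{h_2h_3\ne0},\qquad
|\partial_{h_1}\NN|\lesssim H(|h_0|+H)^{\alpha-1}.$$
The product $a_2(x-te_2)a_3(x-te_1-te_2)$ has compact support in $(x,t)$. The bound on
$\KK_a$ therefore follows from \eqref{tails}.

Define $\mathcal T_a\zeta$ by differentiating $\PP\KK_a[Q,Q+s\zeta]$ under the integral sign at
$s=0$. The projection $\PP$ is given by pairing with exponentially decaying functions. Thus, by
the bound on $\partial_{h_1}\NN$ and Cauchy--Schwarz, removing $e$ costs at most
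$C_\varrho\Lambda^C$ times
$$\|e\|_{L^2_{x_2,\dots,x_d}L^1_{x_1}}\lesssim\|e\|^{3/4}\|\jb x^2e\|^{1/4}.$$
The other two terms in \eqref{linearK} come from the Lipschitz bound for $F'$.

For \eqref{onto}, compactness of the unit sphere of $E$ reduces us to finding, for a given
$\zeta\ne0$, one triple with $\mathcal T_a\zeta\ne0$. Take a nonzero functional
$v\mapsto\Re\int v\bar\phi$ that factors through $\PP$, and a point $x_0$ with $\phi(x_0)\ne0$.
Choose $x_*$ so that $\tilde\zeta=\zeta_\varrho(\cdot-x_*)$ does not vanish at $x_0$. Put
$$a_2=B\chi\big((x-x_0)/w\big),\qquad a_3=e^{i\vartheta}a_2 ,$$
with $\chi\ge0$. Let $\Theta(\vartheta)$ be the value of the functional on $\mathcal T_a\zeta$.

Where $h_2h_3=0$, the function $\NN$ does not depend on the phase of $h_3$. So only the region
$|x-x_0|+|t|\lesssim w$ contributes to the nonconstant Fourier coefficients of $\Theta$. For
large $B$ we may set $h_0=h_1=0$ there in $\partial_{h_1}\NN$, with an error $o(B^\alpha)$. The
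term containing $F_{\bar u}$ then averages to zero in $\theta_2$. The term containing $F_u$ gives
$-\beta\,e^{-i\vartheta}\tilde\zeta$, where
$$\beta=\frac{1+\alpha/2}{2\pi}\int_0^{2\pi}\big||h_2|+|h_3|e^{i\theta}\big|^\alpha\cos\theta\,d\theta$$
is positive if $h_2h_3\ne0$. Hence the first Fourier coefficient of $\Theta$ has modulus
$$B^\alpha w^{d+1}\big(c\,|\tilde\zeta(x_0)\phi(x_0)|+o(1)\big)\qquad(B\to\infty,\ w\to0).$$
Fix $B$ large, and then $w$ so small that also $\|a_2\|\le1$. Then $\Theta(\vartheta)\ne0$ for some
$\vartheta$.
\end{proof}

\section{Ill-posedness: The case $\gamma>\gamma_c$}\label{sec:chain}

\subsection{Construction of the data}
Fix $\gamma>\gamma_c$ and a Schwartz function $u_*$, near which $u_0$ is to lie. We choose
$\theta$ small, then $A$ large, then $j_0$ large. For $j\ge j_0-1$ put
$$V_j=\exp(A^j),\qquad\lambda_j^2=\theta^{-j}A^{j+1},\qquad\delta_j=V_j^{-1/A^2},\qquad
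\tau_j=V_j^{-3/4}.$$
Then $\varrho=\lambda_j/\lambda_{j-1}$ is constant. We take $A$ so large that
$(A/\theta)^{\gamma_c}<A^\gamma$, which gives
\begin{equation}\label{summable}
\sum_j\lambda_j^{|s_c|}(\log V_j)^{-\gamma}<\infty .
\end{equation}
The constants $C,c$ do not depend on $\theta$ or $A$. At level $j$, the letter $\Lambda$ denotes a
quantity bounded by a power of $\log V_j$, with constants that may depend on $\theta$ and $A$.

Fix $n>j_0$. We first describe the perturbations we intend to produce. Put $t_{n+1}=0$ and
choose $\zin_n\in E$ of norm $\delta_{n+1}/V_{n+1}$. For $j=n,\dots,j_0$ in turn, let $T_j$ be the
first time at which $\zeta_j=e^{T_j\LL}\zin_j$ has norm $\delta_j$. Put
$t_j=t_{j+1}+T_j/\lambda_j^2$. Choose a triple $a^j$ attaining the maximum in \eqref{onto} for
$\zeta_j$, and set
$$\zin_{j-1}=\frac{\lambda_{j-1}}{2V_j}\,\mathcal T_{a^j}\zeta_j .$$
Then $|\zin_j|$ is within a factor $\Lambda$ of $\delta_{j+1}/V_{j+1}$. By \eqref{gap}, $\mu T_j$ is
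within a factor $2$ of $A^{j+1}$. Hence
\begin{equation}\label{times}
\theta^j/2\mu\le t_j-t_{j+1}\le t_j\le4\theta^j/\mu .
\end{equation}

Next we define the data, from the lowest level upward. They depend on parameters
$z_j\in E_\eps$ with $|z_j|\le V_j^{-1/2}$, where $\eps=\mu/40A$. Each level $j$ has a rest frame,
in which its standing wave is $e^{i(\lambda_j^2t+\phi_j)}Q_{\lambda_j}$. The \emph{coordinates of level
$j$} are obtained from this frame by undoing the scaling and the phase, so that the wave
becomes $Q$. The frame of level $j_0-1$ is the original one, and $\phi_{j_0-1}=0$. This level
contains $u_*$ in place of a standing wave.

To add level $j$, work in the frame of level $j-1$, and form $\sum G_ih_i|_{t=0}$ with $V=V_j$ and
$t_*=t_j$. Write $a^j=(x_*,a_2,a_3)$ and $\phi=\lambda_{j-1}^2t_j+\phi_{j-1}$. The four data are
as follows:
\begin{itemize}
\item $h_0$ is the datum already constructed;
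\item $h_1=e^{i\phi_j}(Q+z_j)_{\lambda_j}(\cdot-x_*/\lambda_{j-1})$, where $\phi_j=\phi-\lambda_j^2t_j$;
\item for $i=2,3$, $h_i$ is the datum of the unforced solution that equals
$e^{i\phi}(a_i)_{\lambda_{j-1}}$ at time $t_j$.
\end{itemize}
The frame of level $j$ is obtained by undoing $G_1$ and the translation. By
Lemma~\ref{lem:sigma}, $\|h_i\|_\Sigma\le\Lambda$ for $i\ge1$. By induction
$\|h_0\|_\Sigma\le V_{j-1}^3=V_j^{3/A}$. Also
\begin{equation}\label{lowmass}
\|h_0\|+\|h_2\|+\|h_3\|\le C\lambda_{j-1}^{|s_c|}.
\end{equation}

Let $u^0_n$ be the solution with the datum obtained at level $n$. Let $u^1_n$ be the solution in
which $z_n$ is replaced by $z_n+\zin_n$. For $\iota=0,1$ put $\Phi_n^\iota=u^\iota_n$. Apply
Lemma~\ref{lem:coll} to $\Phi^\iota_j$ for $j=n,\dots,j_0$, each time letting
$\Phi^\iota_{j-1}$ be the resulting $\psi_0$. This is allowed, since the force of $\Phi^\iota_j$ is at
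most $V_{j+1}^{-3/4}\le V_j^{-2}$. Up to changes of frame,
\begin{equation}\label{peel}
\Phi^\iota_j=\Phi^\iota_{j-1}+\sum_{i=1}^3G_i\psi^\iota_{j,i}+r^\iota_j .
\end{equation}
This decomposition holds for all values of the parameters.

We now choose the $z_j$. In the coordinates of level $j$, the interval $[0,t_j-\tau_j]$ has a
length $T$ with $e^{\eps T}\le V_j^{1/10}$, by \eqref{times}. On it the force $f_j$ of
$\psi^0_{j,1}$ has norm at most $V_j^{-1}$, by Lemma~\ref{lem:coll}(b). So
Lemma~\ref{lem:tune} defines a continuous map $(z_j)_j\mapsto(z(f_j))_j$ of our product of balls
into itself. We take a fixed point, which exists by Brouwer's theorem. Then, in the
coordinates of level $j$,
\begin{equation}\label{base}
\|\psi^0_{j,1}-Q\|_X\le V_j^{-1/2}\qquad\text{for }t\le t_j-\tau_j .
\end{equation}

On this time interval the other three waves cannot amplify much. By \eqref{times} and
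\eqref{lowmass}, their Lipschitz constant \eqref{lip} is at most $V_j^{C\theta}$. We fix $\theta$
small compared with the exponent in Lemma~\ref{lem:coll}(b). Then, for both values of $\iota$,
\begin{equation}\label{others}
\begin{gathered}
\text{$\Phi^\iota_{j-1}$, $\psi^\iota_{j,2}$, $\psi^\iota_{j,3}$ stay within $V_j^{-1-c}$ in $L^2$ of the unforced}\\
\text{solutions with data $h_0$, $h_2$, $h_3$, for }t\le t_j-\tau_j .
\end{gathered}
\end{equation}

\subsection{Amplification}
Let $D_j=\Phi^1_j-\Phi^0_j$, in the coordinates of level $j$. We show by downward induction that
at time $t_{j+1}+\tau_{j+1}$, or at time $0$ if $j=n$,
\begin{equation}\label{in}
\|D_j\|\le\Lambda V_{j+1}^{-1},\qquad|\PP D_j-\zin_j|\le\delta_j|\zin_j| ,
\end{equation}
and that at time $t_j-\tau_j$,
\begin{equation}\label{out}
\|D_j-\zeta_j\|\le\Lambda\delta_j^2 .
\end{equation}
For $j=n$, \eqref{in} holds by definition. We first deduce \eqref{out} from \eqref{in}.

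Drop the index from $D_j$ and $V_j$. Let $s$ be the rescaled time, with $s=0$ at the time of
\eqref{in}. By \eqref{peel} and \eqref{base}, $\Phi^0_j=Q+Y+\rho$. Here $\|\rho\|_X\le V^{-c}$, and $Y$
is the sum of the other three waves. By \eqref{lowmass} and the local theory, $Y$ has $X$ norm
$O(\varrho^{-|s_c|})$ on each interval $I_k=[k,k+1]$. This is small when $A$ is large. The centers
of these waves stay at distance at least $V^{1/5}$ from the origin. So by \eqref{tails},
$|Y|\le V^{-c}$ for $|x|\le V^{1/8}$. We have
\begin{gather*}
\partial_sD=\LL D+\mathcal WD+f,\\
|\mathcal W|\lesssim(1+|Y|+|\rho|+|D|)^{\alpha-1}(|Y|+|\rho|+|D|).
\end{gather*}
The force satisfies $\|f\|_{L^1L^2}\le\Lambda V_{j+1}^{-1-c}\le V^{-1}|\zin_j|$, by
Lemma~\ref{lem:coll}(b) at level $j+1$.

Put $\sigma_k=\|D\|_{X(I_k)}$ and
$$\kappa_k=(V^{-c}+\sigma_k)\sigma_k+\|f\|_{L^1(I_k;L^2)},$$
and suppose for now that $\sigma_k\le\delta_j^{1/2}$. The eigenfunctions decay exponentially, so
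$Y$ contributes only $O(V^{-c})$ to $\PP\mathcal W$ and to $\mathcal W\PP$. By \eqref{holder}, it follows that
$\PP\mathcal WD$ and $\mathcal W\PP D$ are $O(\kappa_k)$ in $L^1(I_k;L^2)$. The remaining term
$\mathcal W(1-\PP)D$ is bounded by a small constant times $\|(1-\PP)D\|_{X(I_k)}$. Thus
\eqref{gap}, Strichartz estimates on unit intervals and a discrete Gronwall inequality give
\begin{align*}
\|(1-\PP)D\|_{X(I_k)}&\lesssim e^{(\mu-g)k}\|D(0)\|+\sum_{l\le k}e^{(\mu-g)(k-l)}\kappa_l ,\\
\sup_{s\in I_k}|\PP D(s)-e^{s\LL}\PP D(0)|&\le\Lambda\sum_{l\le k}e^{\mu(k-l)}\kappa_l .
\end{align*}
We strengthen the supposition to
\begin{equation}\label{boot}
\sigma_k\le\Lambda\big(e^{\mu k}|\zin_j|+e^{(\mu-g)k}\|D(0)\|\big).
\end{equation}
We know that $\|D(0)\|\le\Lambda\delta_{j+1}^{-1}|\zin_j|$, that
$e^{\mu T_j}|\zin_j|\le\Lambda\delta_j$, and that $e^{-gT_j}\le V_{j+1}^{-c}$. So \eqref{boot} implies
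$\sigma_k\le\delta_j^{1/2}$, and also
$$\sum_le^{-\mu l}\kappa_l\le\Lambda|\zin_j|
\big(V^{-c}\delta_{j+1}^{-1}+\delta_j+\delta_{j+1}^{-2}V_{j+1}^{-c}\big)\le\Lambda\delta_j|\zin_j| ,$$
because $\delta_{j+1}=V^{-1/A}$ and $A$ is large. The factor $\delta_j$ beats every power of
$\log V$, so \eqref{boot} holds by a continuity argument. The same estimates give \eqref{out}.
The time shifts $\tau_j$, $\tau_{j+1}$ contribute only $O(\Lambda\tau_j)$.

\subsection{Transfer to the next level}
Let $j>j_0$ and assume \eqref{out}. Let $S$ be $\psi^1_{j,1}(t_j-\tau_j)$ in the coordinates of level
$j$. By \eqref{peel}, \eqref{base}, \eqref{others} and \eqref{out},
$$S=Q+\zeta_j+e,\qquad\|e\|\le\delta_j^{3/2},\qquad\|S\|_\Sigma\le\Lambda .$$
Let $R$ be $\Phi^0_{j-1}(t_j-\tau_j)$ in the coordinates of level $j-1$. Then $\|R\|\le\Lambda$. By
\eqref{base} at level $j-1$, \eqref{times} and \eqref{tails}, we also have
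$\|\jb x^{-1}(R-Q)\|\le V_{j-1}^{-c}$.

Apply Lemma~\ref{lem:coll}(c) for $\iota=0,1$ and subtract. By \eqref{others}, the two solutions
$\tilde\psi$ differ by $O(V_j^{-1-c})$. By \eqref{Kholder}, \eqref{base} and \eqref{others}, we may
replace the arguments of $\KK$ by $R$, by $S$ or $Q$, and by the profiles in $a^j$. The phases
agree by the choice of $\phi_j$. Hence at time $t_j+\tau_j$,
$$D_{j-1}=\frac{\lambda_{j-1}}{2V_j}\Big(\KK_{a^j}[R,S]-\KK_{a^j}[R,Q]+O(V_j^{-c})\Big).$$
Lemma~\ref{lem:transfer} now gives $\|D_{j-1}\|\le\Lambda V_j^{-1}$ and
$$|\PP D_{j-1}-\zin_{j-1}|\le\Lambda\big(\delta_j^{1/8}+V_{j-1}^{-c}+V_j^{-c}\delta_j^{-1}\big)|\zin_{j-1}| .$$
Since $\delta_j=\delta_{j-1}^A$ and $A$ is large, the factor on the right is at most $\delta_{j-1}$. This
is \eqref{in} at level $j-1$, and the induction is complete.

\subsection{Proof of Theorem~\ref{thm:ip}}
Return to the original frame. The three waves added at level $j$ have $L^2$ norm
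$O(\lambda_j^{|s_c|})$. By Lemma~\ref{lem:coll}(a), all but $O(V_j^{-1})$ of this norm lies at
frequencies $|\xi|\ge V_j/2$. So by \eqref{peel} and \eqref{summable},
\begin{equation}\label{tail}
\sup_{n\ge j}\|u^\iota_n-\Phi^\iota_j\|_{L^\infty\HH_\gamma}\to0\qquad(j\to\infty).
\end{equation}
The same holds in $L^p([0,1]\times B)$ for each ball $B$. Indeed $r^\iota_j$ is $O(V_j^{-3/4})$ in $X$,
and by \eqref{tails} the waves of level $j$, which move at speed at least $V_j$, have norm
$O(V_j^{-c})$ in that space.

For fixed $j$, the functions $\Phi^\iota_j$ are bounded in $L^\infty\Sigma$ uniformly in $n$. Their
time derivatives are bounded in $L^\infty L^2$, apart from a force of norm $V_{j+1}^{-3/4}$. Hence the
sequences $u^\iota_n$ are totally bounded in $C^0([0,1];\HH_\gamma)$ and in $L^p_{\rm loc}$. Pass to a
subsequence along which both converge. The limits $u^0,u^1$ are distributional solutions. They have
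the same datum $u_0$, because $\|u^1_n(0)-u^0_n(0)\|=\lambda_n^{|s_c|}|\zin_n|\to0$. By
\eqref{summable}, $u_0$ is as close to $u_*$ as we wish if $j_0$ is large. So these data are dense.

Finally fix $j\ge j_0$. At frequencies $|\xi|\le V_j^2$, the levels above $j$ contribute
$O(V_{j+1}^{-1/2})$ to $u_n^\iota$ in $L^2$. By \eqref{out}, for every $n>j$,
$$\sup_{0\le t\le4\theta^j/\mu}\big\|P_{V_j^2}(u^1_n-u^0_n)(t)\big\|\ge\delta_j/2 .$$
This passes to the limit. Since $j$ is arbitrary, $u^0$ and $u^1$ differ on every interval
$[0,T]$. \qed

\end{document}
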